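# The isomorphism problem for solvable groups of finite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that isomorphism is decidable for finitely presented virtually solvable groups of finite rank, and for finitely generated virtually solvable groups of rational matrices. Both results extend Segal's 1990 theorem on virtually polycyclic groups. An effective algebraic hull turns an isomorphism into a rational point on a coset of an algebraic group, subject to $p$-adic conditions. We then show that the existence of such points is decidable, although the relevant automorphism groups need not be $S$-arithmetic.

## 1. Introduction

A group has *finite rank* if, for some $r$, each finitely generated subgroup can be generated by $r$ elements. For finitely generated virtually solvable groups, this is equivalent to each of the following: having finite abelian ranks, being minimax, and having no section $(\mathbb Z/p)\wr\mathbb Z$ [Kr, LR].

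**Previous results.** The isomorphism problem is undecidable for finitely presented solvable groups of derived length 3 [BGS]. Grunewald and Segal solved it for finitely generated nilpotent groups [GS1]. Segal solved it for virtually polycyclic groups [Se2], and recently solved the profinite isomorphism problem for the same class [Se3]. Some special metabelian families are treated in [BMO].

For finitely presented solvable groups of finite rank, the word problem was solved in [CR]. The orbit algorithm behind [GS1] was extended to $S$-arithmetic groups in [GS2]. To my knowledge, the isomorphism problem for solvable groups of finite rank has remained open, even in the torsion-free case.

**New results.**

**Theorem A.** *There is an algorithm which, given two finite sets of invertible rational matrices generating virtually solvable groups, decides whether these groups are isomorphic.*

**Theorem B.** *There is an algorithm which, given two finite presentations of virtually solvable groups of finite rank, decides whether these groups are isomorphic.*

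As in Segal's theorem, the inputs are promised to lie in the stated class. No complexity bound is claimed.

The groups in Theorem A are exactly the finitely generated residually finite virtually solvable groups of finite rank. They need not be finitely presentable. By restriction of scalars, the theorem also holds for matrices over number fields. The groups in Theorem B need not be residually finite, or even Hopfian. Combining Theorem B with [Kr] and [LMS] gives the following.

**Corollary.** *The isomorphism problem is decidable for finitely presented virtually solvable groups with no section $(\mathbb Z/p)\wr\mathbb Z$, and for finitely presented residually finite groups of polynomial subgroup growth.*

**Method.** The starting point is the approach of Deré and Pengitore [DP] to $\operatorname{Aut}(\Gamma)$, which builds on work of Mostow, Arapura–Nori and Baues–Grunewald. They embed $\Gamma$ in an algebraic hull in which the Fitting subgroup is the unipotent part. Rigidity of tori then leaves only finitely many actions on $\Gamma/\operatorname{Fitt}(\Gamma)$, up to inner automorphisms. The automorphisms acting trivially on this quotient lie in an algebraic group.

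We make this effective and apply it to isomorphisms between two groups. The obstacle is that the resulting automorphism group need not be $S$-arithmetic, as [DP, §7] shows for $BS(1,p)\times BS(1,q)$. We show that it is always cut out by *open, first-order definable* subgroups of $p$-adic groups. Theorem C solves the orbit problem in that generality.

## 2. Conventions and quoted results

A subset of $\mathbb Q_p^n$ is *definable* if we have a first-order formula for it in the language of rings with a predicate for $\mathbb Z_p$. Varieties are given by equations over $\mathbb Q$. We freely use elimination theory and linear algebra over $\mathbb Z$ and $\overline{\mathbb Q}$.

For a finitely generated group $G$, let $G(m)$ be the intersection of the kernels of all homomorphisms $G\to\operatorname{Sym}(m)$. It has finite index and is respected by isomorphisms. For large $m$ it lies in any given subgroup of finite index.

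**(F1)** The first-order theory of $\mathbb Q_p$ is decidable, uniformly in $p$ (Ax–Kochen [AK], Ershov).

**(F2)** Given a rational representation $\rho$ of $\mathrm{GL}_d$ over $\mathbb Q$, rational vectors $a,b$, and $q\ge1$, one can decide whether $\rho(g)a=b$ for some $g\in \mathrm{GL}_d(\mathbb Z)$ with $g\equiv1 \pmod q$. This is a case of Algorithm A of [GS1].

**(F3)** For a linear algebraic $\mathbb Q$-group $A$ and a compact open subgroup $C$ of its finite adelic points, $A(\mathbb Q)\backslash A(\mathbb A_f)/C$ is finite [Bo, Theorem 5.1]. If $V$ is a unipotent $\mathbb Q$-group and $S$ is a finite set of primes, then $V(\mathbb Z[1/S])$ is dense in $\prod_{p\in S}V(\mathbb Q_p)$.

**(F4)** Let $L$ be a $\mathbb Q_p$-group with reductive identity component. Then $L(\mathbb Q_p)=C\Omega C$, where $C$ is a compact subset and $\Omega=\{\mu(p)\}$, with $\mu$ ranging over the cocharacters of a maximal split torus. This follows from the Cartan decomposition [Ti, 3.3].

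**(F5)** The multiplicative relations among given nonzero algebraic numbers are computable [Ma]. Hence, for finitely generated diagonal groups over $\overline{\mathbb Q}$, one can compute presentations and decide membership.

**(F6)** Let $G$ be finitely generated and virtually solvable of finite rank. Then $E=\operatorname{Fitt}(G)$ is nilpotent and $G/E$ is virtually abelian. The finite residual $R$ of $G$ is a direct product of finitely many quasicyclic groups. The group $G/R$ is virtually torsion-free and linear over $\mathbb Q$. See [LR, Chapter 5] and [KL, §1].

**(F7)** For $G$ as in (F6), there is an epimorphism $G^*\to G$ from a finitely generated virtually solvable $\mathbb Q$-linear group, under which the preimage of $\operatorname{Fitt}(G)$ is nilpotent [KL, Theorem 1.5].

In the notation of (F6), we also have
$$R\le [E,E],\qquad \operatorname{Fitt}(G/R)=E/R. \tag{1}$$
The first statement holds because finitely generated virtually metabelian groups are residually finite (P. Hall). For the second, let $E^+$ be the preimage of $\operatorname{Fitt}(G/R)$. Both $E$ and $E^+/[E,E]$ are nilpotent, so $E^+$ is nilpotent by Hall's criterion.

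## 3. Rational points with open local conditions

**Theorem C.** *Suppose we are given:*

- *a $\mathbb Q$-subgroup $A\le \mathrm{GL}_d$;*
- *a closed $\mathbb Q$-subvariety $X\subseteq \mathrm{GL}_d$ which, over $\overline{\mathbb Q}$, is empty or a coset $Ax$;*
- *a finite set $S$ of primes;*
- *for each $p\in S$, a definable open subgroup $K_p\le A(\mathbb Q_p)$, and a definable set $X_p\subseteq X(\mathbb Q_p)$ which is empty or a coset $K_py_p$.*

*Then one can decide whether some $x\in X\cap \mathrm{GL}_d(\mathbb Z[1/S])$ lies in $X_p$ for all $p\in S$.*

The groups $K_p$ need not be compact or of finite index.

*Proof.* Call such an $x$ a *solution*. We compute a bound for the denominators of some solution, if one exists, and then apply (F2).

For $g\in \mathrm{GL}_d(\mathbb Q_p)$, let $\ell(g)$ be the least $r\ge0$ such that $p^rg$ and $p^rg^{-1}$ are integral. Then $\ell(gh)\le\ell(g)+\ell(h)$. The sets $K_p[r]=\{g\in K_p:\ell(g)\le r\}$ are compact, open in $K_p$, symmetric and definable.

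**Step 1.** *We can find $r$ and a normal unipotent $\mathbb Q$-subgroup $V\le A$ such that each $K_p$ is generated by $K_p[r]$ and $K_p\cap V(\mathbb Q_p)$.*

Consider a rational basis in which $A$ is block upper triangular. Let $g\mapsto g^\flat$ be the projection to the block diagonal, and let $V$ be its kernel. Using (F1), search for such a block form and an $r$ such that, for all $p\in S$,
$$\forall g\in K_p\ \ \exists s\in K_p[r]:\qquad (gs)^\flat=1\ \text{ or }\ \ell((gs)^\flat)<\ell(g^\flat). \tag{2}$$
By induction on $\ell(g^\flat)$, (2) implies the required generation.

To see that the search ends, take the block form given by a composition series of the $A$-module $\mathbb Q^d$. The image $L$ of $A$ then has reductive identity component. The map $A(\mathbb Q_p)\to L(\mathbb Q_p)$ is open, so $H=K_p^\flat$ is an open subgroup of $L(\mathbb Q_p)=C\Omega C$.

Fix a compact open subgroup $J\le H$. Cover $C$ by finitely many cosets $Jc_i$, and also by finitely many cosets $c'_jJ$. Then
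$$H=\bigcup_{i,j}J\,(H\cap c_i\Omega c'_j)\,J.$$
Each nonempty set $H\cap c_i\Omega c'_j$ is a right coset of $\Omega_i=H\cap c_i\Omega c_i^{-1}$. Hence $H=\bigcup_i C'\Omega_iC'$ for some compact $C'\subseteq H$.

Each $\Omega_i$ is diagonalizable, and its eigenvalues are powers of $p$. Their exponents embed $\Omega_i$ in $\mathbb Z^d$. Let $\nu$ be the resulting supremum norm. Choose $b$ such that, for all $i$:

- $|\ell(cac')-\nu(a)|\le b$ for all $c,c'\in C'$ and $a\in\Omega_i$;
- every point of the real span of $\Omega_i$ is within distance $b$ of $\Omega_i$.

Let $h=cac'\in H$. If $\nu(a)<3b+1$, put $\sigma=h^{-1}$. Otherwise, choose $a'\in\Omega_i$ within distance $b$ of the point of the segment $[0,a]$ at distance $3b+1$ from $a$. Put $\sigma=c'^{-1}a^{-1}a'c'$. Then $\nu(a^{-1}a')\le4b+1$, and
$$\ell(h\sigma)=\ell(ca'c')\le\nu(a')+b\le\nu(a)-b-1<\ell(h).$$
In both cases $\sigma$ lies in a compact subset of $H$ that does not depend on $h$. The open sets $K_p[r]^\flat$ exhaust $H$, so one of them contains this subset. This proves (2) for large $r$.

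**Step 2.** Put $K=\prod_{p\in S}K_p$ and $K[t]=\prod_{p\in S}K_p[t]$. Put $\Delta=A(\mathbb Z[1/S])\cap K$, embedded diagonally. *We can find $t$ with $K=\Delta K[t]$.*

Search for $t$ and a finite set $\Sigma\subseteq\Delta$ such that
$$K[t]\,K[r]\subseteq\Sigma\,K[t]. \tag{3}$$
This condition is decidable. For each $p$, (F1) determines which subsets of $\Sigma$ occur as $\{\sigma:g\in\sigma K_p[t]\}$ with $g\in K_p[t]K_p[r]$. Condition (3) says that any choice of one such subset for each $p$ has nonempty intersection.

The search ends. Indeed, $\Delta\backslash K/K[0]$ injects into the finite set in (F3), taken with $C=K[0]\times\prod_{p\notin S}A(\mathbb Z_p)$. So $K=\Delta K[t]$ for some $t$, and compactness of $K[t]K[r]$ provides $\Sigma$.

Conversely, suppose (3) holds. Then $\Delta K[t]$ is stable under right multiplication by $K[r]$. Put $V_S=\prod_{p\in S}V(\mathbb Q_p)$, and take $g\in K[t]$ and $v\in K\cap V_S$. By (F3), there is $\delta\in V(\mathbb Z[1/S])$ with
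$$\delta^{-1}gvg^{-1}\in gK[0]g^{-1}.$$
Then $\delta\in\Delta$ and $gv\in\delta gK[0]\subseteq\Delta K[t]$. So $\Delta K[t]$ is also stable under right multiplication by $K\cap V_S$. By Step 1, it equals $K$.

**Step 3.** If $X$ or some $X_p$ is empty, answer no. Otherwise, find $t'$ such that each $X_p$ contains a point $y_p$ with $\ell(y_p)\le t'$. If $x$ is a solution, then $(xy_p^{-1})_p\in\delta K[t]$ for some $\delta\in\Delta$. So $\delta^{-1}x$ is a solution lying in
$$B=\{g\in \mathrm{GL}_d(\mathbb Z[1/S]):\ell(g)\le t+t'\text{ at every }p\in S\}.$$

Using (F1) and openness, find $q$ such that, for each $p\in S$, all elements of $A(\mathbb Z_p)$ congruent to $1$ modulo $q$ lie in $K_p$. Let $\Theta\le \mathrm{GL}_d(\mathbb Z)$ be the principal congruence subgroup of level $q$. The lattices $g^{-1}\mathbb Z^d$ with $g\in B$ form a finite computable set, so $B$ is a computable finite union of cosets $\Theta h$.

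Since $A\cap\Theta\le\Delta$, either all points of $X\cap\Theta h$ are solutions or none are. It therefore suffices to decide whether $X'=Xh^{-1}$ meets $\Theta$. If it does, we find a point of $X\cap\Theta h$ by enumeration and test it using (F1).

Choose $e$ such that $A$ and $X'$ are cut out in $\mathrm{GL}_d$ by polynomials of degree at most $e$. In the space of all polynomials of degree at most $e$, compute the subspaces $I_A$ and $I_{X'}$ vanishing on $A$ and $X'$. For the action $(gf)(z)=f(zg)$ we have
$$g\in X'\iff Ag=X'\iff gI_{X'}=I_A.$$
In particular, the two subspaces have the same dimension. Let $a$ and $a'$ be primitive integral vectors spanning the top exterior powers of $I_{X'}$ and $I_A$. For $g\in\Theta$, the last condition says $ga=\pm a'$. This is decidable by (F2). ∎

## 4. Closures of unipotent groups

For a virtually unipotent group $N\le \mathrm{GL}_n(\mathbb Q)$, write $N_p$ for its closure in $\mathrm{GL}_n(\mathbb Q_p)$.

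We use standard Mal'cev theory; see [Se1]. Let $N$ be unipotent, with Zariski closure $F=\exp\mathfrak f$. Then $N$ is the union of its finitely generated Zariski-dense subgroups $Y$. For each such $Y$, every element of $F(\mathbb Q)$ has a positive power in $Y$. Moreover, $Y_p$ is open in $F(\mathbb Q_p)$ and is the pro-$p$ completion of $Y$. In particular, $N_p=\bigcup Y_p$ is open in $F(\mathbb Q_p)$.

**Lemma 1.** *Let $N$ be unipotent, with Zariski closure $F$.*

*(a) An element $g\in F(\mathbb Q)$ lies in $N_p$ if and only if $g^e\in N$ for some $e$ prime to $p$. Hence $g\in N$ if and only if $g\in N_p$ for all $p$.*

*(b) For a $\mathbb Q$-subgroup $W\le F$, we have $N_p\cap W(\mathbb Q_p)=(N\cap W)_p$.*

*(c) Let $P$ be the quotient of a closed unipotent subgroup of $\mathrm{GL}_{n'}(\mathbb Q_p)$ by a closed normal subgroup. Every homomorphism $\alpha:N\to P$ extends continuously to $N_p$.*

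*Proof.* (a) If $p\nmid e$, then $g$ lies in the closure of $\langle g^e\rangle$. Conversely, let $g\in Y_p$. Then $Y$ has finite index in the nilpotent group $\langle Y,g\rangle$ and is dense in its pro-$p$ completion. So the index $e$ is prime to $p$, and $g^e\in Y$.

(b) The left side is open in $W(\mathbb Q_p)$, so its rational points are dense in it. By (a), they lie in $(N\cap W)_p$.

(c) Finitely generated subgroups of $P$ have pro-$p$ closure. So $\alpha|_Y$ extends continuously to $Y_p$, and $e$-th roots in $P$ are unique when $p\nmid e$. By (a), the extension agrees with $\alpha$ on $N\cap Y_p$. Thus $\alpha$ is continuous. It extends to $N_p$ because $P$ is locally compact, hence complete. ∎

Call a subset of $\mathrm{GL}_n(\mathbb Q_p)$ *standard* if it is a union of at most $3^{n^2}$ sets of the form
$$g\,\exp(\mathfrak d)\,z_1^{\mathbb Z_p}\cdots z_{n^2}^{\mathbb Z_p},$$
where $g\in \mathrm{GL}_n(\mathbb Q_p)$, $\mathfrak d$ is a linear space of nilpotent matrices, and the $z_i$ are unipotent. Standard sets are closed. They form a single definable family, so first-order formulas can quantify over them.

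Let $\Gamma\le \mathrm{GL}_n(\mathbb Q)$ be given by finitely many generators, and let $Z\subseteq\Gamma$ be finite. Define $\operatorname{cl}_p(Z)$ as the intersection of all standard subgroups that contain $Z$ and are normalized by the generators of $\Gamma$. An empty intersection means $\mathrm{GL}_n(\mathbb Q_p)$.

**Lemma 2.** *The set $\operatorname{cl}_p(Z)$ is definable and contains the normal closure $N$ of $Z$ in $\Gamma$. If $N$ is virtually unipotent, then $\operatorname{cl}_p(Z)=N_p$.*

*Proof.* The first sentence is clear. For the second, it suffices to show that $N_p$ is standard.

The group $N$ acts on the sum of the composition factors of $\mathbb Q^n$ with unipotent kernel and finite image. By Minkowski's lemma, the image has order at most $3^{n^2}$. So it suffices to write each open subgroup $L$ of a unipotent group $F(\mathbb Q_p)$ as $\exp(\mathfrak d)z_1^{\mathbb Z_p}\cdots z_h^{\mathbb Z_p}$ with $h\le\dim F$.

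Choose a central series $(F_i)$ of $F$ with one-dimensional factors. If $L$ is compact, the factors of the series $(L\cap F_i)$ are isomorphic to $\mathbb Z_p$. This gives the required form with $\mathfrak d=0$.

Otherwise, take the last $i$ for which $L\cap F_i$ is unbounded. The set $\log(L\cap F_i)$ is closed, unbounded and stable under multiplication by $\mathbb Z_p$. Rescale an unbounded sequence in it to norm one, and let $v$ be a limit point. The set then contains the line $\mathbb Q_pv$.

For $g\in L$, the polynomial map $t\mapsto[g,\exp tv]$ takes values in the bounded group $L\cap F_{i+1}$, so it is constant. Since $L$ is Zariski dense, $v$ is central. Now apply induction on dimension to $F/\exp(\mathbb Q_pv)$. ∎

**Lemma 3.** *Suppose that $N$ in Lemma 2 is unipotent. Then one can compute its Zariski closure $F$, and a finite set of primes outside which $N_p=F(\mathbb Q_p)\cap \mathrm{GL}_n(\mathbb Z_p)$. Membership in $N$ is decidable.*

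*Proof.* The Lie algebra $\mathfrak f$ is the smallest $\Gamma$-invariant Lie algebra containing $\log Z$. Choose a basis adapted to a central series. By enumerating $N$, rescale this basis so that its exponentials $z_i$ lie in $N$.

The map $(a_i)\mapsto\prod z_i^{a_i}$ onto $F$ and its inverse are polynomial over $\mathbb Q$. Exclude the primes in the denominators of these maps, of the generators of $\Gamma$, and of their inverses. For all other $p$,
$$F(\mathbb Q_p)\cap \mathrm{GL}_n(\mathbb Z_p)=\prod z_i^{\mathbb Z_p}\subseteq N_p\subseteq \mathrm{GL}_n(\mathbb Z_p).$$
By Lemma 1(a), membership in $N$ now needs to be tested at only finitely many primes. Lemma 2 and (F1) do this. ∎

## 5. An effective hull

Let $\Gamma\le \mathrm{GL}_n(\mathbb Q)$ be virtually solvable and given by finitely many generators. Choose an odd prime $l$ with $\Gamma\le \mathrm{GL}_n(\mathbb Z_l)$, and let $\Gamma^\circ$ be the kernel of reduction modulo $l$.

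The eigenvalues of elements of $\Gamma^\circ$ lie in the torsion-free group $1+l\overline{\mathbb Z}_l$. Hence $\Gamma^\circ$ is torsion-free and all its subgroups have connected Zariski closure. By the Lie–Kolchin theorem, $\Gamma^\circ$ is triangularizable over $\overline{\mathbb Q}$.

Membership in $\Gamma$ is decidable, a result going back to Kopytov [Ko]. Indeed, coset representatives reduce the question to $\Gamma^\circ$. Then (F5) reduces it to the unipotent part of $\Gamma^\circ$. That part is normally generated by the relators of the diagonal image, so Lemma 3 applies.

An assignment $\gamma_i\mapsto q_i\in\operatorname{Sym}(m)$ on generators defines a homomorphism exactly when the matrix group $\langle(\gamma_i,q_i)\rangle$ contains no element $(1,q)$ with $q\ne1$. So we can compute $\Gamma/\Gamma(m)$ and generators of $\Gamma(m)$.

The next result is an effective variant of the construction in [DP, §3]. It allows finite normal subgroups.

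**Proposition 4.** *For $m\ge[\Gamma:\Gamma^\circ]$, one can compute a faithful rational representation of $\Gamma$ in which $\Gamma(m)$ is triangularizable over $\overline{\mathbb Q}$ and the set of unipotent elements of $\Gamma$ is $N=\operatorname{Fitt}(\Gamma(m))$.*

*Proof.* We have $\Gamma(m)\le\Gamma^\circ$. By finding idempotents in the commutant, decompose $\overline{\mathbb Q}^n$ into indecomposable $\Gamma(m)$-modules $V_j$. Triangularize each $V_j$, and let $\chi_j$ be its first diagonal character.

The full diagonal image of $\Gamma(m)$ is free abelian, and (F5) gives a basis for it. Let $\sigma$ be a faithful unipotent representation of this image, viewed as a representation of $\Gamma(m)$. Put
$$\rho_0=\sigma\oplus\bigoplus_jV_j\otimes\chi_j^{-1}.$$
On $\ker\sigma$ all the $\chi_j$ are trivial, so $\rho_0$ is faithful.

Let $x$ lie in a nilpotent normal subgroup of $\Gamma(m)$. Then $\operatorname{Ad}(x)$ is unipotent on the Lie algebra of the Zariski closure of $\Gamma(m)$. This closure is connected, so the semisimple part of $x$ centralizes $\Gamma(m)$. It therefore acts on the indecomposable module $V_j$ as a scalar, which must be $\chi_j(x)$. Thus $\rho_0(x)$ is unipotent.

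Conversely, $\rho_0$ is triangular, so the elements with unipotent image form a nilpotent normal subgroup. This subgroup is therefore $N$.

Finally, restrict scalars from a field of definition of $\rho_0$ to $\mathbb Q$, induce to $\Gamma$, and add the regular representation of $\Gamma/\Gamma(m)$. Since $N$ is normal in $\Gamma$, the result has the stated properties. ∎

Replace $\Gamma$ by its image in this representation. Put $\Lambda=\Gamma/N$ and $\Lambda^0=\Gamma(m)/N$. Then $\Lambda^0$ is the diagonal image of $\Gamma(m)$. By (F5), we can compute a finite presentation of the virtually abelian group $\Lambda$. Its relators normally generate $N$, so Lemmas 2 and 3 apply to $N$. The Zariski closure $F=\exp\mathfrak f$ of $N$ satisfies $\Gamma\cap F=N$.

Now take two groups $\Gamma_1,\Gamma_2$ and apply this construction to both, with the same $m$. Every isomorphism $\Gamma_1\to\Gamma_2$ carries $\Gamma_1(m)$ to $\Gamma_2(m)$ and $N_1$ to $N_2$. The following is the effective form of rigidity of tori that we need.

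**Proposition 5.** *One can compute a finite set $\mathcal B$ of isomorphisms $\Lambda_1\to\Lambda_2$ such that every isomorphism $\Gamma_1\to\Gamma_2$, after composition with an inner automorphism, induces a member of $\mathcal B$.*

*Proof.* For either group, triangularize the adjoint action of $\Gamma(m)$ on $\mathfrak f\otimes\overline{\mathbb Q}$. The diagonal gives a homomorphism $\omega:\Lambda^0\to(\overline{\mathbb Q}^{\times})^{\dim\mathfrak f}$.

The preimage of $\ker\omega$ in $\Gamma(m)$ is normal, acts unipotently on $\mathfrak f$, and is abelian modulo $N$. It is therefore nilpotent, and so equals $N$. Thus $\omega$ is injective. Consequently, only finitely many elements of $\Lambda^0$ have a given characteristic polynomial on $\mathfrak f$, and (F5) lists them.

An isomorphism $\Gamma_1\to\Gamma_2$ induces an isomorphism $\mathfrak f_1\to\mathfrak f_2$ intertwining the adjoint actions. So it preserves these characteristic polynomials. Applying this to generators of $\Lambda_1^0$ gives a computable finite list of candidates for the induced isomorphism $\Lambda_1^0\to\Lambda_2^0$. There are also only finitely many isomorphisms between the finite groups $Q_i=\Lambda_i/\Lambda_i^0$.

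Fix one isomorphism of each kind, compatible with the actions. Finding an isomorphism $\Lambda_1\to\Lambda_2$ that induces both amounts to solving a finite linear system in $\Lambda_2^0$. The solutions, if any, form a torsor under $Z^1(Q_2,\Lambda_2^0)$. Conjugation by elements of $\Lambda_2^0$ accounts for the coboundaries. Since $H^1(Q_2,\Lambda_2^0)$ is finite and computable, we can list representatives. ∎

## 6. Proof of Theorem A

Fix $\beta\in\mathcal B$, and use it to identify $\Lambda_1$ and $\Lambda_2$ with one group $\Lambda$. It suffices to decide whether some isomorphism $\Gamma_1\to\Gamma_2$ induces the identity on $\Lambda$.

Choose tuples $t_i=(t_{i,1},\dots,t_{i,r})$ of words in the generators of $\Gamma_i$, for $i=1,2$, such that:

- $t_i$ includes the given generators, and $t_{i,1}=1$;
- $t_{1,s}$ and $t_{2,s}$ have the same image in $\Lambda$, for every $s$.

Let $\mathcal W$ be a finite set of defining relators for $\Lambda$ on these images.

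### The variety of isomorphisms

For a field $k\supseteq\mathbb Q$, the group $F_i(k)\Gamma_i$ is an extension of $\Lambda$ with kernel $F_i(k)$. Call an isomorphism $\varphi:F_i(k)\Gamma_i\to F_j(k)\Gamma_j$ *marked* if it induces the identity on $\Lambda$ and its restriction $\theta$ to $F_i(k)$ comes from a $k$-linear Lie algebra isomorphism.

Write $\varphi(t_{i,s})=u_st_{j,s}$, where $u_s=u_s(\varphi)\in F_j(k)$. By the usual presentation of an extension, data $(\theta,u_1,\dots,u_r)$ define a marked isomorphism exactly when
$$\theta\circ\operatorname{Ad}(t_{i,s})=\operatorname{Ad}(u_st_{j,s})\circ\theta,\qquad \theta(w(t_i))=w(u_1t_{j,1},\dots,u_rt_{j,r}) \tag{4}$$
for all $s$ and all $w\in\mathcal W$. These are polynomial equations over $\mathbb Q$. Similar equations are used for polycyclic groups in [Se3]. By Mal'cev theory, every isomorphism $\Gamma_i\to\Gamma_j$ inducing the identity on $\Lambda$ extends to a marked isomorphism over $\mathbb Q$.

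We now represent marked isomorphisms by matrices. Let $n$ bound the matrix sizes of both groups. Let $P_i$ be the universal enveloping algebra of $\mathfrak f_i$ modulo the $n$-th power of its augmentation ideal. This algebra is finite-dimensional. The matrix representation of $\mathfrak f_i$ factors through it, so $\mathfrak f_i$ and $F_i=\exp\mathfrak f_i$ embed in $P_i$.

If $\dim\mathfrak f_1\ne\dim\mathfrak f_2$ or $\dim P_1\ne\dim P_2$, the groups are not isomorphic. Otherwise, put $d=r\dim P_1$. The Zariski-dense subgroup $N_i$ of $F_i$ spans $P_i$, so we can choose a basis of $P_i$ consisting of elements of $N_i$.

The map $\theta$ extends to an algebra isomorphism $P_i\otimes k\to P_j\otimes k$. Represent $\varphi$ by the block diagonal matrix in $\mathrm{GL}_d(k)$ whose $s$-th block is
$$z\longmapsto\theta(z)\,u_s.$$
This respects composition. Since $u_1=1$, the first block is $\theta$. The $s$-th block sends $1$ to $u_s$. So $\theta$ and the $u_s$ are linear functions of the matrix.

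By (4), the marked isomorphisms over $k$ are therefore the $k$-points of a computable closed $\mathbb Q$-subvariety $X_{ij}\subseteq \mathrm{GL}_d$. The variety $A=X_{22}$ is a group, and $X=X_{12}$ is empty or a coset $Ax$.

### The local conditions

Put $\Gamma_i^{(p)}=N_{i,p}\Gamma_i$. Its intersection with $F_i(\mathbb Q_p)$ is $N_{i,p}$. Define
$$X_{ij,p}=\{\varphi\in X_{ij}(\mathbb Q_p):\varphi(\Gamma_i^{(p)})=\Gamma_j^{(p)}\}.$$
Then $K_p=X_{22,p}$ is a group, and $X_p=X_{12,p}$ is empty or a right coset of it. We claim that
$$\varphi\in X_{ij,p}\iff u_s(\varphi)\in N_{j,p}\ \text{ and }\ u_s(\varphi^{-1})\in N_{i,p}\ \text{ for all }s. \tag{5}$$
The forward implication is clear. Conversely, if all $u_s(\varphi)$ lie in $N_{j,p}$, then $\varphi(\Gamma_i)\le\Gamma_j^{(p)}$. So $\varphi(N_i)\le N_{j,p}$, and continuity gives $\varphi(N_{i,p})\le N_{j,p}$. The same applies to $\varphi^{-1}$.

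By (5) and Lemma 2, $K_p$ and $X_p$ are definable, and $K_p$ is open in $A(\mathbb Q_p)$.

A rational point $\varphi\in X(\mathbb Q)$ maps $\Gamma_1$ onto $\Gamma_2$ exactly when $u_s(\varphi)\in N_2$ and $u_s(\varphi^{-1})\in N_1$ for all $s$. By Lemma 1(a), this holds exactly when $\varphi\in X_p$ for every $p$.

Let $L_{i,p}$ be the $\mathbb Z_p$-span of the chosen basis of $P_i$. The two realizations of $F_i$, in matrices and in $P_i$, are related by explicit mutually inverse polynomial maps. So Lemma 3 gives a computable finite set $S_\beta$ of primes outside which
$$N_{i,p}=F_i(\mathbb Q_p)\cap L_{i,p}\qquad(i=1,2).$$
For $p\notin S_\beta$, the set $N_{i,p}$ spans $L_{i,p}$, since it contains the basis.

Let $p\notin S_\beta$. If $\varphi\in X_p$, then each block of $\varphi$ maps $N_{1,p}$ onto $N_{2,p}$, so $\varphi\in \mathrm{GL}_d(\mathbb Z_p)$. Conversely, if $\varphi\in X(\mathbb Q_p)\cap \mathrm{GL}_d(\mathbb Z_p)$, then applying the blocks of $\varphi^{\pm1}$ to $1$ verifies the right side of (5). Thus $X_p=X(\mathbb Q_p)\cap \mathrm{GL}_d(\mathbb Z_p)$.

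For any finite $S\supseteq S_\beta$ and any $\varphi\in X(\mathbb Q)$, we conclude that
$$\varphi(\Gamma_1)=\Gamma_2\iff \varphi\in \mathrm{GL}_d(\mathbb Z[1/S])\ \text{ and }\ \varphi\in X_p\text{ for all }p\in S. \tag{6}$$
Theorem C decides whether such a $\varphi$ exists. Doing this for each $\beta\in\mathcal B$ proves Theorem A. ∎

## 7. Proof of Theorem B

Two things remain to be done. We must pass from a presentation to matrices, and we must decide whether some isomorphism between the quotients by the finite residuals lifts.

### 7.1 Canonical linear quotients

Let $G$ be a virtually solvable group of finite rank, given by a finite presentation, with finite residual $R$. For $c\ge1$, put
$$B=[G(c),G(c)],\qquad \bar B=B/\gamma_{c+1}(B).$$
Let $T_c(G)\le B$ be the preimage of the torsion subgroup of the nilpotent group $\bar B$. Isomorphisms respect the subgroups $T_c$.

**Lemma 6.** *There is a procedure which, given the presentation and $c$, either runs forever or outputs a rational representation of $G$ with kernel $T_c(G)$. For all large $c$, it halts and $T_c(G)=R$.*

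*Proof.* The Reidemeister–Schreier method gives a presentation of $G(c)$. From it we obtain a finite set $Z$ normally generating $B$, and a rational representation of $G$ with kernel $B$, induced from the abelian group $G(c)/B$. So it suffices to find a rational representation $\rho$ of $G$ with $B\cap\ker\rho=T_c(G)$.

Enumerate the rational representations $\rho$ of $G$ for which $\rho(Z)$ consists of unipotent matrices. Let $\mathfrak b$ be the smallest $\rho(G)$-invariant Lie algebra containing $\log\rho(Z)$. Keep $\rho$ if $\mathfrak b$ consists of nilpotent matrices and has class at most $c$. Then $\rho(B)$ is a torsion-free quotient of $\bar B$ of Hirsch length $\dim\mathfrak b$. So $\rho$ is as required exactly when the Hirsch length satisfies $h(\bar B)\le\dim\mathfrak b$.

This inequality is semidecidable. We can enumerate the valid equations in $G/\gamma_{c+1}(B)$. Search for a finite set $Y\subseteq\bar B$ containing the image of $Z$, an integer $e\ge1$, and finitely many valid equations of two kinds:

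- equations expressing $xy^ex^{-1}$ as a word in $Y$, for each $y\in Y$ and each generator or inverse generator $x$ of $G$;
- relations on $Y$ which present, among nilpotent groups of class at most $c$, a group of Hirsch length at most $\dim\mathfrak b$.

Suppose these are found. The elements of $\bar B$ with a positive power in $\langle Y\rangle$ form a subgroup, because $\bar B$ is nilpotent. This subgroup is $G$-invariant and contains the image of $Z$, so it is $\bar B$. Hence $h(\bar B)=h(\langle Y\rangle)\le\dim\mathfrak b$. Conversely, if the inequality holds, then such equations exist for any $Y$ that contains the image of $Z$ and generates a subgroup of full Hirsch length. We run these searches for all $\rho$ in parallel.

Finally, let $\rho$ be a faithful rational representation of $G/R$. For large $c$, the group $\rho(G(c))$ is triangularizable, so $\rho(B)$ is unipotent. For large $c$ we also have $B\le\operatorname{Fitt}(G)$ and $\gamma_{c+1}(B)=1$. Moreover $R\le B$, since $G/B$ is residually finite. So $T_c(G)=R$, and the search succeeds for this $\rho$. ∎

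### 7.2 The algorithm

Isomorphism of finitely presented groups is semidecidable. So it suffices to give a procedure that halts exactly when the given groups $G_1,G_2$ are not isomorphic.

We will guess covers as in (F7). The test is designed so that a wrong guess cannot produce a wrong answer, and so the guesses never have to be verified.

A *trial* consists of integers $c,m$, a nonempty finite set $S$ of primes, and, for $i=1,2$, an assignment of a matrix $x^*\in \mathrm{GL}_{n_i}(\mathbb Q)$ to each generator $x$ of $G_i$. We run all trials in parallel. Each proceeds as follows.

Use Lemma 6 to realize $\Gamma_i=G_i/T_c(G_i)$ by matrices. Carry out the constructions of §§5–6 with parameter $m$. Abandon the trial if $m$ is too small for Proposition 4, or if $S$ fails to contain some $S_\beta$. If $\mathcal B$ is empty or the dimensions in §6 disagree, then $\Gamma_1\not\cong\Gamma_2$, and we correctly report $G_1\not\cong G_2$.

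Otherwise, consider each $\beta\in\mathcal B$. Let $\tilde\Gamma_i$ be generated by the matrices $\operatorname{diag}(\bar x,x^*)$, where $\bar x$ is the image of the generator $x$ in $\Gamma_i$. Write $\pi$ for the projection to the upper left block.

The words $t_i$ define generating tuples of $G_i$ and of $\tilde\Gamma_i$. Denote the latter tuple by $\tilde t_i$. By Tietze transformations, compute a finite set $\mathcal R_i$ of defining relators for $G_i$ on the former. In $\tilde\Gamma_i$, consider the normal closures
$$\tilde N_i=\langle\!\langle\mathcal W(\tilde t_i)\rangle\!\rangle=\pi^{-1}(N_i),\qquad M_i=\langle\!\langle\mathcal R_i(\tilde t_i)\rangle\!\rangle.$$

Say that $\varphi\in X_{ij,p}$ *lifts at $p$* if there are $v_1,\dots,v_r\in\operatorname{cl}_p(\mathcal W(\tilde t_j))$ such that
$$\pi(v_s)=u_s(\varphi),\qquad w(v_1\tilde t_{j,1},\dots,v_r\tilde t_{j,r})\in\operatorname{cl}_p(\mathcal R_j(\tilde t_j)) \tag{7}$$
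for all $s$ and all $w\in\mathcal R_i$. Let $X'_{ij,p}$ be the set of $\varphi\in X_{ij,p}$ such that both $\varphi$ and $\varphi^{-1}$ lift at $p$. This set is definable.

Using (F1), check for each $p\in S$ that $X'_{22,p}$ is an open subgroup of $A(\mathbb Q_p)$, and that $X'_{12,p}$ is empty or a right coset of it. If a check fails, abandon the trial. Otherwise, apply Theorem C with these local conditions. If there is no solution for any $\beta$, report $G_1\not\cong G_2$.

**Every such report is correct.** Suppose $\alpha:G_1\to G_2$ is an isomorphism. It induces an isomorphism $\varphi:\Gamma_1\to\Gamma_2$. After composing $\alpha$ with an inner automorphism, we may assume that $\varphi$ induces some $\beta\in\mathcal B$. Then $\varphi$ satisfies the right side of (6).

Represent $\alpha(t_{1,s})t_{2,s}^{-1}\in G_2$ by a word, and let $v_s$ be the value of this word in $\tilde\Gamma_2$. Then $\pi(v_s)=u_s(\varphi)$, so $v_s\in\tilde N_2$. Since $\alpha$ is a homomorphism, $w(v_1\tilde t_{2,1},\dots,v_r\tilde t_{2,r})\in M_2$ for every $w\in\mathcal R_1$. By the first sentence of Lemma 2, $\varphi$ lifts at every $p$. The same holds for $\varphi^{-1}$. So $\varphi$ is a solution, and no report is made.

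It remains to exhibit a trial which is not abandoned, and in which any solution yields an isomorphism $G_1\to G_2$.

### 7.3 A good trial

Take $c$ so large that Lemma 6 halts and $\Gamma_i=G_i/R_i$ for both groups. We omit the index $i$ when discussing one group.

Choose $G^*\to G$ as in (F7). Passing to a subgroup, we may assume that $G^*$ is generated by lifts $x^*$ of the generators of $G$. Represent $G^*$ by matrices as in Proposition 4.

The preimage $E^*$ of $\operatorname{Fitt}(G)$ is nilpotent and normal. So its unipotent elements form a subgroup $U^*$ that has finite index in $E^*$ and is normal in $G^*$. By (1), the image $\bar U$ of $U^*$ in $\Gamma$ has finite index in $\operatorname{Fitt}(\Gamma)$. The group $\Gamma/\bar U$ is virtually polycyclic, hence residually finite. So, for all large $m$,
$$N=\Gamma(m)\cap\operatorname{Fitt}(\Gamma)\le\bar U.$$
Fix such an $m$ for both groups, large enough for Proposition 4. Let $S$ contain all the sets $S_\beta$ and all primes that occur as orders of elements of $R_1$ or $R_2$.

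For this trial we have $\tilde\Gamma\cong G^*$, $\tilde\Gamma/M=G$ and $(\ker\pi)/M=R$. The unipotent elements of $\tilde N$ form the finite-index subgroup $U=\tilde N\cap U^*$, and $\pi(U)=N$. In particular, $\tilde N$ and $M$ are virtually unipotent. By Lemma 2, the two sets $\operatorname{cl}_p$ in (7) are $\tilde N_{j,p}$ and $M_{j,p}$.

Put $R^0=U\cap\ker\pi$ and $M^0=U\cap M$. The divisible group $R$ has no proper subgroup of finite index, so
$$R^0/M^0\cong R,\qquad \tilde N=UM.$$
Let $\tilde F$ be the Zariski closure of $U$, and let $W$ be the kernel of the surjection $\pi:\tilde F\to F$. Every element of $W(\mathbb Q)$ has a positive power in $R^0$, and hence one in $M^0$. So $M^0$ is Zariski dense in $W$, and
$$M^0_p\text{ is open in }W(\mathbb Q_p). \tag{8}$$

Define
$$G^{(p)}=U_p\tilde\Gamma/M_p.$$
Similar local completions are used in [KL]. We have $\tilde N_p=U_pM$ and $M_p=M^0_pM$. An element of $U_p\cap\tilde\Gamma$ is unipotent and projects into $\Gamma\cap F=N$, so $U_p\cap\tilde\Gamma=U$. Therefore $G^{(p)}$ is an extension of $\Lambda$ with kernel $\tilde N_p/M_p\cong U_p/M^0_p$.

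There are natural maps $G\to G^{(p)}\to\Gamma^{(p)}$. By Lemma 1(b), the second map has kernel $R^0_p/M^0_p$. By (8), $R$ maps onto this kernel. By Lemma 1(a), the kernel of $R\to R_p^0/M^0_p$ is the subgroup $R_{p'}$ of elements of order prime to $p$. Hence
$$\text{the preimage of }\Gamma\text{ in }G^{(p)}\text{ is }G/R_{p'}. \tag{9}$$

Condition (7) now has a simple meaning. A point $\varphi\in X_{ij,p}$ lifts at $p$ exactly when there is a homomorphism $G_i\to G_j^{(p)}$ lying over $\varphi:\Gamma_i\to\Gamma_j^{(p)}$.

**Lifting is preserved by composition.** Let $a:G_i\to G_j^{(p)}$ and $b:G_j\to G_k^{(p)}$ lie over $\varphi$ and $\psi$. Pull $b$ back to $\tilde\Gamma_j$. Since $\psi$ is marked, $b$ maps $U_j$ into $U_{k,p}/M^0_{k,p}$. By Lemma 1(c), this restriction extends continuously to $U_{j,p}$.

By density, the extension is $\tilde\Gamma_j$-equivariant, kills $M^0_{j,p}$, and lies over $\psi$. Since $U_{j,p}\cap\tilde\Gamma_j=U_j$, it combines with $b$ to give a homomorphism $\hat b:G_j^{(p)}\to G_k^{(p)}$ over $\psi$. Then $\hat b\circ a$ lies over $\psi\varphi$.

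Identity maps lift, with all $v_s=1$. Thus $X'_{22,p}$ is a group, and $X'_{12,p}$ is empty or a right coset of it.

**The group $X'_{22,p}$ is open.** We omit the index $2$. Let $\varphi\in K_p$ be close to the identity, so that the $u_s(\varphi)$ are close to $1$. In logarithmic coordinates, $\pi:\tilde F\to F$ is a linear surjection. So the $u_s(\varphi)$ have preimages $v_s\in\tilde F(\mathbb Q_p)$ close to $1$, and these lie in the open subgroup $U_p$.

For each of the finitely many $w\in\mathcal R$, the element
$$w(v_1\tilde t_1,\dots,v_r\tilde t_r)\;w(\tilde t)^{-1}$$
lies in $\tilde F(\mathbb Q_p)$ and is close to $1$. Its image under $\pi$ is $\varphi(w(t))\,w(t)^{-1}=1$. By (8), it lies in $M^0_p$. Since $w(\tilde t)\in M$, condition (7) holds. The same argument applies to $\varphi^{-1}$.

So this trial is not abandoned.

**A solution gives an isomorphism.** Let $\varphi$ be a solution. By (6), it restricts to an isomorphism $\Gamma_1\to\Gamma_2$. By (9), for each $p\in S$ there is a homomorphism $G_1\to G_2/(R_2)_{p'}$ lying over $\varphi$.

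The group $R_2$ is the direct product of its $p$-components for $p\in S$. So $G_2$ is the fibre product of the groups $G_2/(R_2)_{p'}$ over $\Gamma_2$. The local lifts therefore combine to give a homomorphism $\alpha:G_1\to G_2$ over $\varphi$. In the same way we obtain $\alpha':G_2\to G_1$ over $\varphi^{-1}$.

The endomorphism $\alpha'\alpha$ induces the identity on $G_1/R_1$. Put $E=\operatorname{Fitt}(G_1)$. By (1), $\alpha'\alpha$ preserves $E$ and induces the identity on $G_1/E$ and on $E/[E,E]$. It therefore induces the identity on every lower central factor of the nilpotent group $E$. So $\alpha'\alpha$ is an automorphism of $G_1$. Likewise, $\alpha\alpha'$ is an automorphism of $G_2$. Hence $\alpha$ is an isomorphism.

Thus, if $G_1\not\cong G_2$, the good trial finds no solution and reports this. Theorem B follows. ∎
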